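\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\tn}{\widetilde\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}

\title{Stable gradient, vorticity and density blowup of smooth vacuum solutions to multi-dimensional compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

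\begin{document}
\maketitle

\begin{abstract}
We study the full compressible Euler equations in dimension $d\ge2$ for a gas whose sound speed vanishes like the distance to the vacuum boundary. An ODE assigns a waiting time to each boundary point. Under one open sign condition, the solution is smooth near that point up to this time and blows up along a universal self-similar profile. No symmetry, analyticity or smallness is assumed, and vorticity and entropy variations are allowed. For an open set of data, the first singularity is of this type and the vorticity blows up. If the entropy is bounded, the gas attains the physical vacuum condition and every weak continuation pushes the boundary outward. If the initial density vanishes slowly enough at the boundary, the density blows up as well.
\end{abstract}

\section{Introduction}

The motion of an ideal gas in $\R^d$, $d\ge2$, is described by the full compressible Euler equations
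\begin{equation}\label{Euler}
\begin{split}
\pa_t\rho+\dv(\rho u)&=0,\\
\rho(\pa_tu+u\cdot\nabla u)+\nabla p&=0,\\
\pa_tp+u\cdot\nabla p+\ga p\dv u&=0
\end{split}
\end{equation}
for the density $\rho$, the velocity $u$ and the pressure $p$, where $\ga>1$. The sound speed and the entropy are
\[
c=\sqrt{\ga p/\rho},\qquad S=\log(p\rho^{-\ga}).
\]
Constant $S$ gives the isentropic equations, and these are the shallow water equations when $\ga=d=2$. The gas fills a bounded domain $\Omega(t)$ surrounded by vacuum:
\begin{equation}\label{BC}
\rho,p>0\ \text{ in }\Omega(t),\qquad p=0\ \text{ on }\pa\Omega(t),\qquad \pa\Omega(t)\text{ moves with velocity }u.
\end{equation}
Let $\Omega=\Omega(0)$ be smooth. Let $y$ be a smooth function on $\overline\Omega$ that is positive in $\Omega$ and equals the distance to $\pa\Omega$ near $\pa\Omega$. For $a\ge0$ we take initial data
\begin{equation}\label{IC}
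\rho_0=y^a\varrho,\qquad p_0=y^{a+2}\varpi,\qquad u_0,\varrho,\varpi\in C^\infty(\overline\Omega),\qquad \varrho,\varpi>0 .
\end{equation}
Thus $c_0$ is comparable to $y$. The entropy is bounded exactly when $a=\frac2{\ga-1}$. We write $\mathcal X_a$ for the set of these data, with the $C^\infty$ topology on $(\pa\Omega,u_0,\varrho,\varpi)$. A solution is called smooth if it has the form \eqref{IC}, with factors that are smooth in space and time up to the moving boundary.

The dynamics depends on the rate at which $c$ vanishes. Under the physical vacuum condition
\begin{equation}\label{PV}
0<\pa_nc^2<\infty\quad\text{on }\pa\Omega(t),
\end{equation}
where $n$ is the inner normal, the boundary accelerates, and local well-posedness is known \cite{CS,IT,JM15}. For the data \eqref{IC}, the boundary particles instead travel at constant velocity. With bounded entropy such solutions exist for a short time, but in general they cannot last \cite{JM,LY,MUK,Serre}. Jang and Masmoudi \cite{JM} conjectured that this regime ends, after a waiting time, with a transition to \eqref{PV}.

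Jang, Liu and Masmoudi \cite{JLM1} constructed self-similar waiting time solutions of the one-dimensional isentropic equations for $1<\ga<3$. In \cite{JLM2} they proved that the same gradient blowup occurs for a finite-codimensional set of square integrable data, and they raised the question of how generic it is. Both papers rely on Riemann invariants and the Burgers equation. These tools are lost in higher dimensions and when the entropy varies.

Our aim is to describe the end of the waiting time in any dimension, for smooth data with vorticity and entropy. Define $b$, $\si$, $\la$, $\nu$, $\mu$ by
\begin{equation}\label{exponents}
\begin{gathered}
b=a+2,\qquad \si=\frac2{\ga+1},\qquad \la^2=\frac{(1-\si)(2-\si)}b,\\
(\nu-\si)(\nu-\si+1)=2(b+1)\la^2\ \text{ with }\nu>\si,\qquad \mu=\frac1{\nu+\si}.
\end{gathered}
\end{equation}
We have $\ga\si=2-\si$ and $0<\la<1<\nu$. If $a=\frac2{\ga-1}$, then $\nu=2-\si$ and $\mu=\frac12$.

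By a \emph{weak continuation} past a time $T_*$ we mean any distributional solution in $\R^d$ of the conservation laws of mass and momentum that starts from $(\rho,\rho u)(T_*)$ and satisfies $\rho,p\ge0$ and $\rho,\rho|u|^2,p\in L^\infty_tL^1_x$. No entropy condition is imposed.

\begin{theorem}\label{thm1}
Let $d\ge2$, $\ga>1$ and $a\ge0$. There is a nonempty open set $\mathcal U\subset\mathcal X_a$, containing isentropic data if $a=\frac2{\ga-1}$, whose elements launch solutions of \eqref{Euler}--\eqref{IC} with the following properties.
\begin{enumerate}
\item There are $T_*<\infty$ and $x_*\in\pa\Omega(T_*)$ such that the solution is smooth for $0\le t\le T_*$ except at $(T_*,x_*)$. Up to time $T_*$ the boundary particles move at constant velocity.
\item Let $n_*$ be the inner normal at $x_*$. At the boundary particle that arrives at $x_*$, as $t\to T_*$,
\[
(T_*-t)\nabla u\to-\si\,n_*\otimes n_*,\qquad |\curl u|\asymp(T_*-t)^{-\si}.
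\]
\item There are $C_1,C_2,C_3>0$ such that, at $t=T_*$ and $x=x_*+zn_*$, as $z\to0^+$,
\[
u-u(T_*,x_*)\sim-C_1z^{1-\mu}n_*,\qquad c\sim C_2z^{1-\mu},\qquad\rho\sim C_3z^{\mu(a\nu-\si)}.
\]
\item The velocity and pressure stay bounded. If $a\nu<\si$, which holds for small $a$, then $\sup\rho(t)\asymp(T_*-t)^{a\nu-\si}$. Otherwise $\rho$ stays bounded.
\item If $a=\frac2{\ga-1}$, then \eqref{PV} holds at $(T_*,x_*)$. Moreover, there is $C_4>0$ such that, for all small $s>0$, every weak continuation has positive mass at time $T_*+s$ at distance at least $C_4s^2$ outside the domain enclosed by the freely moving boundary.
\end{enumerate}
\end{theorem}

Theorem \ref{thm1} follows from Theorem \ref{thm2}, a local result that is not restricted to perturbations of a particular solution. It applies to all data in $\mathcal X_a$, near every boundary point where an ODE collapses at a finite time $T(\al)$ and a computable coefficient $A(\al)$ is positive.

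\begin{notation*}
We write $f\asymp g$ if $f\lesssim g\lesssim f$, and $f\sim g$ for asymptotic equivalence. We set $\curl u=\nabla u-(\nabla u)^T$ and $\eps=\frac14\min\{1-\si,\nu-1\}$. The smooth function $\chi:\R\to[0,1]$ equals $1$ on $(-\infty,\frac14]$ and $0$ on $[\frac12,\infty)$.
\end{notation*}

These singularities differ from those known to be stable away from vacuum. In shock formation \cite{BSV,Chr,LS} the density and the vorticity remain bounded. Vorticity blowup was obtained in \cite{Chen,CCSV} from implosions, using a symmetry ansatz. Without symmetry, the implosions of \cite{CGSS,CSV,MRRS} are known to persist only under finitely many conditions on the data. Those of \cite{CSV} are stable in the radial class with zero central pressure, while \cite{CRS} shows that small perturbations of self-similar implosions can produce an earlier shock. Theorem \ref{thm1} gives blowup of the vorticity, and for small $a$ of the density, on an open set with no symmetry. Openness is meant within $\mathcal X_a$, so perturbations keep the orders of vanishing in \eqref{IC}. For $a=0$ the initial density is smooth and positive on $\overline\Omega$, and only the temperature and pressure vanish at the boundary.

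The proof has three steps. In Section \ref{sec2} we construct a planar self-similar profile for every $(\ga,a)$. These profiles are related to the one-dimensional ones of \cite{CSV}. In Section \ref{sec3} we study the Taylor coefficients of the flow at the boundary, which solve a closed hierarchy of ODEs. The first one is a degenerate affine motion, as in \cite{Cam,Sid17}. It determines the waiting time, the second fixes the scale of the profile, and all later ones are subcritical. In Sections \ref{sec4} and \ref{sec5} we estimate the remainder with a singular weight. The combination of Taylor coefficients and singular weights comes from \cite{CH,CSV,JLM2}.

Two further observations make this scheme work for a multi-dimensional system. First, sound speeds are small near the boundary, so we can follow the whole surface $t=T(\al)$ at once. Tangential derivatives then become lower order terms. Second, the similarity variable increases along every sound ray. A large negative power of it absorbs all zeroth order terms in the energy estimate, whatever their size, so no diagonalization or spectral information is needed.

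We do not treat the case $A<0$, where we expect an earlier interior shock. Nor do we construct a continuation past $T_*$. Whether there is a piecewise smooth one satisfying \eqref{PV}, as in \cite{JLM1}, remains open for these data.

\section{Self-similar reformulation}\label{sec2}

Near $\pa\Omega$ we write $x=\al+yn_0(\al)$, where $\al\in\pa\Omega$ and $n_0$ is the inner normal. The gradient in these labels is $\nabla_0=n_0\pa_y+\nabla'$, with $\nabla'$ tangential. To a map $\Psi(t,\al,y)$ with $J=\det\nabla_0\Psi>0$ we associate
\begin{equation}\label{tilde}
\tilde u=\pa_t\Psi,\qquad\tilde\rho=\rho_0J^{-1},\qquad\tilde p=p_0J^{-\ga}.
\end{equation}
As functions of $(t,\Psi)$, these solve the first and third equations in \eqref{Euler}. They solve the second with error $\tilde\rho\,\cE[\Psi]$, where
\begin{equation}\label{E}
\cE[\Psi]=\pa_t^2\Psi+\frac\varpi\varrho\,\cN\,y(b+y\pa_y)J^{-\ga}+\frac{y^2}\varrho\cof(\nabla_0\Psi)\big(J^{-\ga}\nabla_0\varpi+\varpi\nabla'J^{-\ga}\big).
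\end{equation}
Here $\cof G=(\det G)G^{-T}$ and $\cN=\cof(\nabla_0\Psi)n_0$. The vector $\cN$ depends only on $\nabla'\Psi$, and $J=\cN\cdot\pa_y\Psi$.

\subsection{The planar self-similar solution}

For planar flows with constant $\varpi/\varrho$, the equation $\cE=0$ becomes, after normalization,
\begin{equation}\label{planar}
X_{\tau\tau}+\frac{\si(1-\si)}b\,y(b+y\pa_y)X_y^{-\ga}=0,
\end{equation}
where $\tau$ is the time remaining until blowup.

\begin{lemma}\label{profile}
Equation \eqref{planar} has a solution $X$ that is smooth on $\{\tau,y\ge0\}\setminus\{(0,0)\}$ and satisfies $X(\ell\tau,\ell^\nu y)=\ell^{\nu+\si}X(\tau,y)$ for $\ell>0$. Moreover,
\[
X=\tau^\si y+\tau^{\si-\nu}y^2+O(y^3)\ \text{ for fixed }\tau>0,\qquad X_y\ge\tau^\si,\qquad X(0,1)>0,\qquad X_\tau(0,1)>0 .
\]
\end{lemma}

\begin{proof}
Put $X=\tau^\si yf(\xi)$, with $\xi=y\tau^{-\nu}$, $D=\xi\pa_\xi$ and $j=f+Df$. Then $X_y=\tau^\si j$, and \eqref{planar} reads
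\begin{equation}\label{ssode}
(\nu D+1-\si)(\si-\nu D)f=\frac{\si(1-\si)}b(b+D)j^{-\ga}.
\end{equation}
This is the autonomous system
\[
Df=j-f,\qquad(\nu^2-\la^2j^{-\ga-1})Dj=\nu(\nu+2\si-1)(j-f)+\si(1-\si)(f-j^{-\ga}).
\]
Its only equilibrium is $(1,1)$. The eigenvalues there are the roots $m$ of
\[
(\nu m+1-\si)(\nu m-\si)=\la^2(m+1)(m+b).
\]
One root is $1$ by \eqref{exponents}. The product of the roots is negative because $\nu>\la$. The unstable manifold of this saddle gives a solution $f=1+\xi+O(\xi^2)$ that is analytic near $\xi=0$.

This solution enters the region $j>f>1$, where $Df>0$ and $Dj>0$. The region is forward invariant, since $D(j-f)>0$ on $j=f>1$. The vector field grows linearly there, so the solution exists for all $\xi>0$.

Let $v=(\si-\nu D)f$ and $\vartheta=(1-\si)/\nu$. Integrating \eqref{ssode} gives
\begin{equation}\label{vformula}
\nu\xi^\vartheta v=\frac{\si(1-\si)}b\Big(\xi^\vartheta j^{-\ga}+(b-\vartheta)\int_0^\xi\eta^{\vartheta-1}j^{-\ga}(\eta)\,d\eta\Big).
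\end{equation}
Hence $v$ is bounded, and therefore $f=C_0\xi^{\si/\nu}+O(1)$ with $C_0\ge0$. If $C_0=0$, the increasing functions $f$ and $j$ are bounded and converge to a second equilibrium, which is impossible. So $C_0>0$ and $j\asymp\xi^{\si/\nu}$ at infinity. Since $\ga\si/\nu>\vartheta$, formula \eqref{vformula} shows that $\xi^\vartheta v=X_\tau(\tau,1)$ has a finite positive limit.

Thus $X(\cdot,1)$ is $C^1$ up to $\tau=0$ and $X(0,1)=C_0$. By homogeneity, \eqref{planar} at $y=1$ is an ODE for $X(\cdot,1)$ whose leading coefficient is $1+O(\tau^2)$. This gives smoothness at $\tau=0$.
\end{proof}

\subsection{Profiles along the boundary}

Insert the formal series $\Psi=\sum_my^mF_m(t,\al)$ into $\cE[\Psi]=0$. The Cauchy data of the $F_m$ are the Taylor coefficients of $x$ and $u_0$. At order zero,
\[
F_0=\al+tu_0(\al).
\]
Let $\Gamma_t=F_0(t,\pa\Omega)$. The vector $N=\cN|_{y=0}$ is normal to $\Gamma_t$ and depends only on $F_0$. While $N\ne0$, put
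\[
n=\frac N{|N|},\qquad K=b|N|^{1-\ga}\,\frac\varpi\varrho\Big|_{y=0},\qquad h=n\cdot F_1 .
\]
At order one,
\begin{equation}\label{F1}
\ddot F_1=-Kh^{-\ga}n,\qquad F_1(0)=n_0,\quad\dot F_1(0)=\pa_yu_0 .
\end{equation}
For $m\ge2$, the coefficient $F_m$ first enters \eqref{E} through $\pa_t^2\Psi$ and through the term $my^{m-1}N\cdot F_m$ in $J$. So the coefficient of $y^m$ in $\cE[\Psi]$ is $L_mF_m-R_m$, where
\begin{equation}\label{Lm}
L_mG=\ddot G-\frac\ga b\,m(m+b-1)Kh^{-\ga-1}(n\cdot G)\,n
\end{equation}
and $R_m$ depends only on $F_0,\dots,F_{m-1}$ and their tangential derivatives. From now on, $F_m$ denotes the solution of the linear ODE $L_mF_m=R_m$.

\begin{definition}
A point $\al\in\pa\Omega$ is a \emph{collapse point} with waiting time $T=T(\al)<\infty$ if $N\ne0$ on $[0,T]$, $h>0$ on $[0,T)$, and $h\to0$ as $t\to T$.
\end{definition}

At a collapse point we put $\tau=T(\al)-t$ and write $N_*,n_*,K_*,F_*$ for the limits of $N,n,K,F_1$ at $\tau=0$. Lemmas \ref{collapse} and \ref{second} show that $F_*$ exists, and that so does
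\[
A(\al)=\lim_{\tau\to0}\tau^{\nu-\si}\,n_*\cdot F_2 .
\]
The point is called \emph{regular} if $A(\al)>0$. The set of regular collapse points is open, and the profile at such a point is
\begin{equation}\label{Xal}
X_\al(\tau,y)=\frac\kappa BX(\tau,By),\qquad\kappa=\Big(\frac{K_*}{\si(1-\si)}\Big)^{\frac1{\ga+1}},\qquad B=\frac A\kappa .
\end{equation}
The distance to the singular set is measured by the smooth function $r(\tau,y)\asymp\tau+y^{1/\nu}$ defined by
\begin{equation}\label{r}
\frac\tau r+\frac y{r^\nu}=1 .
\end{equation}
The similarity variable is $\zeta=yr^{-\nu}\in[0,1]$. By Lemma \ref{profile}, $X_\al\asymp yr^\si$ and $\pa_yX_\al\asymp r^\si$.

\subsection{Main result}

\begin{theorem}\label{thm2}
Let the data belong to $\mathcal X_a$, and let $\mathcal K\subset\pa\Omega$ be a compact set of regular collapse points. There are $y_1>0$ and a smooth map $\Psi$ on
\[
\mathcal R=\{(t,\al,y):\al\in\mathcal K,\ 0\le y\le y_1,\ 0\le t\le T(\al)\}\setminus\{r=0\},
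\]
with $J>0$, $\Psi|_{t=0}=x$ and $\Psi|_{y=0}=F_0$, such that \eqref{Euler}--\eqref{IC} has a smooth solution on the region parametrized by $\Psi$. It has the following properties.
\begin{enumerate}
\item On $\mathcal R$ we have $\rho\asymp y^ar^{-\si}$, $p\asymp y^br^{-\ga\si}$, $|\nabla u|\lesssim r^{-1}$, and
\begin{equation}\label{asym}
\begin{aligned}
\Psi&=F_0+yF_*+X_\al n_*+O(yr^{\si+\eps}),&
u&=u_0(\al)-\pa_\tau X_\al\,n_*+O(yr^{\si-1+\eps/2}),\\
\rho&=\frac{\rho_0\,(1+O(r^{\eps/2}))}{|N_*|\,\pa_yX_\al},&
p&=\frac{p_0\,(1+O(r^{\eps/2}))}{(|N_*|\,\pa_yX_\al)^\ga}.
\end{aligned}
\end{equation}
\item At $y=0$ we have $\nabla u=-\si\tau^{-1}n_*\otimes n_*+O(\tau^{\eps-1})$. Let $e_*$ span the kernel of $\nabla'F_0+F_1\otimes n_0$ at $\tau=0$. If $(\curl u_0)e_*\ne0$ at $\al$, then $|\curl u|\asymp\tau^{-\si}$ as $\tau\to0$. Otherwise $\tau^\si|\curl u|\to0$.
\item The solution extends to a larger set of the same form that contains the causal past of each point of $\mathcal R$ with $y>0$. This past is compact and does not meet the vacuum. In particular, the solution is unique.
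\end{enumerate}
The width $y_1$ and the constants in the first part are locally uniform in the data.
\end{theorem}

\begin{remark}
The map $\Psi(t,\cdot)$ is a local diffeomorphism, and the equations are understood in this chart. It is injective in the setting of Theorem \ref{thm1}.
\end{remark}

\begin{remark}\label{rest}
If $u_0=0$ on $\pa\Omega$, then $N=n_0$ and $\ddot h=-Kh^{-\ga}$ with $K$ independent of $t$. By conservation of energy, $\al$ is a collapse point exactly when $n_0\cdot\pa_yu_0<\sqrt{2K/(\ga-1)}$. We show in Section \ref{sec6} that it is regular once $n_0\cdot\pa_y^2u_0$ is large enough.
\end{remark}

\section{The ODE hierarchy at $y=0$}\label{sec3}

Let $\al$ range over a small neighborhood $O$ of a compact set of collapse points. We use two classes of smooth functions, with $\pa_\al$ taken at fixed $\tau$:
\begin{align*}
g(\tau,\al)\in S^\ell\quad&\text{if}\quad|\pa_\tau^i\pa_\al^\beta g|\lesssim\tau^{\ell-i}\ \text{ for all }i,\beta,\\
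f(\tau,\al,y)\in\cS^\ell\quad&\text{if}\quad|\pa_\tau^i\pa_y^j\pa_\al^\beta f|\lesssim r^{\ell-i-\nu j}\ \text{ for all }i,j,\beta.
\end{align*}
Here $0\le\tau\le T(\al)$, $y\ge0$ is small, and the singular set is excluded. Orders add under multiplication. We have $r^\ell\in\cS^\ell$, $y\in\cS^\nu$ and $X_\al\in y\cS^\si$. Smooth functions of $(t,x)$ lie in $\cS^0$. The operator $\nabla'$ is taken at fixed $t$, so it maps $\cS^\ell$ to $\cS^{\ell-1}$.

Since $r\asymp\tau$ where $\zeta\le\frac12$, Taylor's formula gives three further facts.
\begin{itemize}
\item If $g\in S^\ell$, then $\chi(\zeta)g\in\cS^\ell$.
\item If $f\in y\cS^\ell$, then the coefficient of $y^m$ in its Taylor series at $y=0$ lies in $S^{\ell-(m-1)\nu}$.
\item If these coefficients vanish up to order $m$, then $f\in y\zeta^m\cS^\ell$.
\end{itemize}

\begin{lemma}\label{collapse}
The set of collapse points is open. On it, $T$ and $F_*$ are smooth, $n_*\cdot F_*=0$, and
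\[
h-\kappa\tau^\si\in S^{\si+\eps},\qquad F_1-F_*-\kappa\tau^\si n_*\in S^{\si+\eps}.
\]
\end{lemma}

\begin{proof}
In local coordinates on $\pa\Omega$, put $Y_j=F_1\cdot\pa_jF_0$. Since $\ddot F_1$ is normal and $\ddot F_0=0$, the quantities $\dot F_1\cdot\pa_jF_0-F_1\cdot\pa_ju_0$ are constant in time. So the tangential part of $\dot F_1$ is an affine function of $(h,Y)$. As $\dot n$ is tangential, \eqref{F1} becomes
\[
\ddot h=-Kh^{-\ga}+\ell_1,\qquad\dot Y=\ell_2,
\]
where $\ell_1,\ell_2$ are affine in $(h,Y)$ with coefficients smooth in $(t,\al)$.

At a collapse point $h$ is bounded, and hence so is $Y$. Near $T$, the function $h$ is concave, positive and tends to zero, so $\dot h<0$. Take $\theta=-\log h$ as the independent variable and put $v=\frac12h^{\ga-1}\dot h^2$. Then
\begin{equation}\label{reg}
v'=K-(\ga-1)v-e^{-\ga\theta}\ell_1,\qquad t'=e^{-\theta/\si}(2v)^{-1/2},\qquad Y'=t'\ell_2 .
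\end{equation}
In particular $v\to v_*=K_*/(\ga-1)$.

Fix a large $\theta_0$. The values of $(v,t,Y)$ at $\theta_0$ depend smoothly on $\al$. For nearby $\al$, the solution of \eqref{reg} exists for all $\theta\ge\theta_0$: the variables $t$ and $Y$ move by $O(e^{-\theta_0/\si})$, and $v$ stays in a compact subset of $(0,\infty)$. So these are collapse points too.

Up to exponentially small coefficients, the variational system of \eqref{reg} is
\[
\delta v'=-(\ga-1)\delta v+K_t\,\delta t,\qquad\delta t'=0,\qquad\delta Y'=0 .
\]
Argue by induction on the order of an $\al$-derivative. The forcing is bounded in the first equation and is $O(e^{-\theta/\si})$ in the others. Gronwall's inequality then bounds all $\al$-derivatives of $(v,t,Y)$. It follows that $T=\lim t$ and $Y_*=\lim Y$ are smooth, and that
\[
Y-Y_*=O(e^{-\theta/\si}),\qquad v-v_*=O(e^{-\eps\theta/\si}),\qquad\tau=\si(2v_*)^{-1/2}e^{-\theta/\si}\big(1+O(e^{-\eps\theta/\si})\big),
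\]
with the same bounds for all derivatives in $(\theta,\al)$. Inverting the last relation gives $h-\kappa\tau^\si\in S^{\si+\eps}$ and $Y-Y_*\in S^1$. Since $\si+\eps<1$, the lemma follows.
\end{proof}

The next lemma shows that the planar equation gives the leading part of $\cE$.

\begin{lemma}\label{reduction}
Define $X_\al$ by \eqref{Xal}, with any smooth $B(\al)>0$. Suppose that
\begin{equation}\label{form}
\Psi-F_0-yF_*-X_\al n_*\in y\cS^{\si+\eps}.
\end{equation}
Then
\begin{equation}\label{NJ}
\cN-N_*\in\cS^{\si+\eps},\qquad J-|N_*|\,\pa_yX_\al\in\cS^{\si+\eps}.
\end{equation}
If also $J\asymp r^\si$, then $\cE[\Psi]\in y\cS^{\si-2+\eps}$.
\end{lemma}

\begin{proof}
We have $\nabla'(\Psi-F_0)\in\cS^{\nu+\si-1}$ and $N-N_*\in\cS^1$. Both classes are contained in $\cS^{\si+\eps}$, which gives the first assertion. The second follows from $J=\cN\cdot\pa_y\Psi$ and $N_*\cdot F_*=0$.

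If $J\asymp r^\si$, then $J^{-\ga}-(|N_*|\pa_yX_\al)^{-\ga}\in\cS^{\si-2+\eps}$. The last term of \eqref{E} lies in $y^2\cS^{\si-3}\subset y\cS^{\si-2+\eps}$. Modulo this class, the other two terms equal
\[
\Big(\pa_\tau^2X_\al+\frac{K_*}b\,y(b+y\pa_y)(\pa_yX_\al)^{-\ga}\Big)n_* .
\]
This vanishes by \eqref{planar} and the choice of $\kappa$.
\end{proof}

Our first approximation is
\[
\Psi^1=F_0+yF_*+X_\al n_*+\chi(\zeta)\,y\,(F_1-F_*-\kappa\tau^\si n_*).
\]
It satisfies \eqref{form}, and its first Taylor coefficients are $F_0$, $F_1$ and $\kappa B\tau^{\si-\nu}n_*$. For small $y$ we have $J\asymp r^\si$. This follows from \eqref{NJ} when $r$ is small, and from $J=|N|h+O(y)$ otherwise.

By Lemma \ref{collapse},
\[
\tau^2L_m=\tau^2\pa_\tau^2-q_m(q_m-1)\,n_*\otimes n_*-P_m,\qquad P_m\in S^\eps,
\]
where $q_m$ is the negative root of $q(q-1)=\la^2m(m+b-1)$. Thus Lemma \ref{Fuchs} applies to $L_m$. By \eqref{exponents}, $q_2=\si-\nu$. Also $\frac12-q_m=(\frac14+\la^2m(m+b-1))^{1/2}$, so $(\frac12-q_m)/m$ decreases in $m$. Comparing with $m=2$ gives
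\begin{equation}\label{gap}
q_m-\big(\si-(m-1)\nu\big)\ge\Big(\frac m2-1\Big)\Big(\nu+\si-\frac12\Big)>\frac14>\eps\qquad(m\ge3).
\end{equation}

\begin{lemma}\label{second}
There is a smooth function $A(\al)$ such that $F_2-A\tau^{\si-\nu}n_*\in S^{\si-\nu+\eps}$.
\end{lemma}

\begin{proof}
Take $B=1$. The coefficient of $y^2$ in $\cE[\Psi^1]$ is $L_2(\kappa\tau^{\si-\nu}n_*-F_2)$. By Lemma \ref{reduction} it lies in $S^{q_2-2+\eps}$. Now apply Lemma \ref{Fuchs}(2).
\end{proof}

From now on all points of $O$ are regular and $B=A/\kappa$.

\begin{proposition}\label{approx}
For each $m\ge2$ there is a map $\Psi^m$ such that, for small $y$,
\[
\Psi^m-\Psi^1\in y\zeta\cS^{\si+\eps},\qquad\cE[\Psi^m]\in y\zeta^m\cS^{\si-2+\eps},\qquad(\Psi^m,\pa_t\Psi^m)|_{t=0}=(x,u_0).
\]
\end{proposition}

\begin{proof}
Any map $\Psi$ with $\Psi-\Psi^1\in y\zeta\cS^{\si+\eps}$ satisfies
\begin{equation}\label{close}
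\nabla_0\Psi-\nabla_0\Psi^1\in\zeta\cS^{\si+\eps},\qquad J[\Psi]/J[\Psi^1]-1\in\zeta\cS^\eps .
\end{equation}
Since $\zeta r^\eps\le y^{\eps/\nu}$, we have $J[\Psi]\asymp r^\si$ for small $y$, and Lemma \ref{reduction} applies.

Suppose that such a map has Taylor coefficients $F_0,\dots,F_{m-1}$, followed by $\hat F_m$. We claim that
\[
F_m-\hat F_m\in S^{\si+\eps-(m-1)\nu}.
\]
For $m=2$ and $\Psi=\Psi^1$, this is Lemma \ref{second}. For $m\ge3$, the coefficient of $y^m$ in $\cE[\Psi]$ is $L_m(\hat F_m-F_m)$, and it lies in $S^{\si-2+\eps-(m-1)\nu}$. The claim then follows from \eqref{gap} and Lemma \ref{Fuchs}(1).

Add to $\Psi$ the term $\chi(\zeta)y^m(F_m-\hat F_m)\in y\zeta\cS^{\si+\eps}$. By induction, we obtain a map with Taylor coefficients $F_0,\dots,F_m$. Its Cauchy data differ from $(x,u_0)$ by $y^{m+1}(g_0,g_1)$, with $g_0,g_1$ smooth. Subtract $\chi(t/T)y^{m+1}(g_0+tg_1)$ and call the result $\Psi^m$. Then $\cE[\Psi^m]$ lies in $y\cS^{\si-2+\eps}$, and its Taylor coefficients vanish up to order $m$.
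\end{proof}

\section{$(V,Q,\Sigma)$ equations and linear analysis}\label{sec4}

We use three standard facts about quasilinear symmetric hyperbolic systems with smooth coefficients \cite{Kato,Majda}.
\begin{itemize}
\item Smooth data give a smooth solution, which continues as long as it is bounded in $C^1$ and stays in a compact subset of the domain of hyperbolicity.
\item If the causal past of a point is compact, the solution at that point is determined by the data in this past.
\item A smooth solution on such a compact past persists under small smooth perturbations of the data.
\end{itemize}

Fix an integer $k\ge d+4$. Let $\Psi=\Psi^m$, let $(\tilde u,\tilde\rho,\tilde p)$ be given by \eqref{tilde}, and let $\tilde c$ and $\tilde S$ be the corresponding sound speed and entropy. We work in the chart $\Psi$ and seek the solution in the form
\begin{equation}\label{ansatz}
u=\tilde u+\tilde cV,\qquad p=\tilde p\,e^{\ga Q},\qquad\rho=\tilde\rho\,e^{Q-\Sigma}.
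\end{equation}
Let $\nabla$ be the Eulerian gradient, and put
\[
\tn=\tilde c\,\nabla,\qquad D_t=\pa_t+V\cdot\tn,\qquad\Phi=(\ga-1)Q+\Sigma,
\]
where $\pa_t$ is taken at fixed $(\al,y)$. Then \eqref{Euler} is equivalent to
\begin{equation}\label{VQS}
\begin{split}
D_tV+e^\Phi\tn Q&=-V\cdot\nabla\tilde u-V\,D_t\log\tilde c-\ga^{-1}(e^\Phi-1)\tn\log\tilde p-\cE[\Psi]/\tilde c,\\
D_tQ+\tn\cdot V&=-V\cdot\tn\big(\log\tilde c+\ga^{-1}\log\tilde p\big),\\
D_t\Sigma&=-\ga^{-1}V\cdot\tn\tilde S .
\end{split}
\end{equation}
Put $U=(V,Q,\Sigma)$. The right side has the form $r^{-1}(\mathbf B(U)U+\mathbf f)$. Since $\tilde c=y\sqrt{\ga\varpi/\varrho}\,J^{-(\ga-1)/2}\asymp yr^{\si-1}$, Proposition \ref{approx} gives
\begin{equation}\label{force}
\mathbf f=(-r\cE[\Psi]/\tilde c,0,0)\in\zeta^m\cS^\eps .
\end{equation}
We also have
\begin{equation}\label{P}
r\tn=\mathbf P\,y\nabla_0,\qquad\mathbf P=r\sqrt{\ga\varpi/\varrho}\;J^{-1/\si}\cof\nabla_0\Psi .
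\end{equation}

Our evolution variable is $s=t/T(\al)\in[0,1]$. Let $Z_0=y\pa_y$, and let $Z_1,Z_2,\dots$ be finitely many vector fields spanning the tangent spaces of $\pa\Omega$, acting at fixed $s$. These fields and $r\pa_s$ preserve each class $\zeta^j\cS^\ell$. Moreover, $y\nabla_0$ is a combination, with smooth coefficients, of $Z_0$, the fields $yZ_i$, and $y\pa_s=(y/r)\,r\pa_s$.

In this section and the next, constants $C$ may depend on $k$ but \emph{not on $m$} or on the exponent $M$ introduced below. Constants that depend on them carry a subscript. We work where $y\le y_0$, and $y_0$ is chosen last.

\begin{lemma}\label{coeff}
If $y_0$ is small, depending on $k$ and $m$, then
\[
\mathbf P,\quad r\nabla\tilde u,\quad r\pa_t\log\tilde c,\quad r\tn\log\tilde\rho,\quad r\tn\log\tilde p
\]
and their derivatives of order at most $k+1$ with respect to the $Z_i$ and $r\pa_s$ are bounded by $C$. The same derivatives of $y/r$ and $\mathbf f$ are bounded by $C_my^{\eps/\nu}$. With $\la_1=\frac{1+\la}2<1$,
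\begin{equation}\label{speed}
|\tn\log y|\le\min\Big\{\frac Cr,\ \frac{\la_1}\tau+C\Big\},\qquad|\tn\al|\le\frac{Cy}r .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{form}, $\nabla_0\Psi$ is a smooth function plus an element of $\cS^\si$. Hence $\pa_t\nabla_0\Psi\in\cS^{\si-1}$ and $(\nabla_0\Psi)^{-1}\in\cS^{-\si}$. Together with \eqref{P}, this shows that all the listed functions lie in $\cS^0$.

By \eqref{close}, they differ from the same functions built from $\Psi^1$ by elements of $\zeta\cS^\eps$. This class also contains $y/r$ and $\mathbf f$. The derivatives in question of any of its elements are $O(\zeta r^\eps)=O(y^{\eps/\nu})$. This proves everything except the bound involving $\la_1$.

For $\Psi^1$, we use \eqref{NJ} and $\pa_yX_\al\ge\kappa\tau^\si$ to get
\[
|\tn\log y|^2=\frac{\ga\varpi}\varrho|\cN|^2J^{-\ga-1}\le\frac{\ga K_*}{b\,\kappa^{\ga+1}\tau^2}(1+Cr^\eps)=\frac{\la^2}{\tau^2}(1+Cr^\eps).
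\]
Passing to $\Psi^m$ costs a factor $1+C_my^{\eps/\nu}$. We use this bound when $r$ is small, and the bound $C/r$ otherwise.
\end{proof}

The system \eqref{VQS} is symmetrized by $\mathbf H=\operatorname{diag}(e^{-\Phi}I,1,1)$. Its spatial symbol is then
\[
\mathbf M(\xi)=(V\cdot\xi)\mathbf H+\begin{pmatrix}0&\xi&0\\\xi^T&0&0\\0&0&0\end{pmatrix}.
\]
Choose $\chi_0\in C_c^\infty(O;[0,1])$ equal to $1$ near $\mathcal K$. For $0<y'\ll y_0$ let
\[
\varphi=\chi_0(\al)\,\chi(y/y_0)\,\big(1-\chi(y/y')\big).
\]
The $Z$-derivatives of $\varphi$ are bounded uniformly in $y_0$ and $y'$. We solve the localized problem
\begin{equation}\label{cut}
\mathbf H\pa_tU+\varphi\,\mathbf M(\tn)U=\varphi\,r^{-1}\mathbf H(\mathbf BU+\mathbf f),\qquad U|_{t=0}=0 .
\end{equation}
After multiplication by $T(\al)$, the left side becomes
\[
\mathbf A^0\pa_sU+r^{-1}\sum_i\mathbf A^iZ_iU,\qquad\mathbf A^0=\mathbf H+O(y/r).
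\]
The matrices $\mathbf A^0,\mathbf A^i$ are symmetric and smooth in $U$. For $|U|\le1$, they and $\mathbf B$ obey the bounds of Lemma \ref{coeff}. Thus \eqref{cut} is symmetric hyperbolic in $s$. Its coefficients are smooth up to $s=1$, and its solution is supported in the support of $\varphi$.

For constants $\Lambda,M\ge1$, define
\[
\Theta=\log\zeta+\Lambda t,\qquad w^2=e^{-2M\Theta}r^{-\eps},\qquad d\mathfrak m=d\al\,\frac{dy}y .
\]

\begin{lemma}[Weighted $L^2$ estimate]\label{linear}
There are $\Lambda$ and $\delta,\theta_0>0$, independent of $m$ and $M$, with the following property. Let $U$ solve \eqref{cut} with $|U|+\sum_i|Z_iU|\le\delta$. Let $W$ be smooth, supported in the support of $\varphi$, and satisfy
\[
\mathbf A^0\pa_sW+r^{-1}\sum_i\mathbf A^iZ_iW=r^{-1}g .
\]
Then
\[
\frac d{ds}\int w^2\,\mathbf A^0W\cdot W\,d\mathfrak m+(\theta_0M-C)\int\frac{w^2|W|^2}r\,d\mathfrak m\le\int\frac{w^2|g|^2}r\,d\mathfrak m .
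\]
\end{lemma}

\begin{proof}
Differentiating \eqref{r} gives
\[
d\log\zeta=\frac{\tau\,d\log y-\nu\,d\tau}{r\Delta},\qquad\Delta=1+(\nu-1)\zeta\in[1,\nu].
\]
Here $\pa_t\tau=-1$ and $|\tn\tau|\le Cy/r$. By \eqref{speed}, for $\Lambda$ large and $y_0$ small,
\[
\pa_t\Theta-|\tn\Theta|\ge\frac{\nu-\la_1-C\tau-Cy/r}{r\Delta}+\Lambda\ge\frac{\nu-1}{\nu r}.
\]
Also $|\pa_t\Theta|+|\tn\Theta|\le C/r$. So for small $\delta$ we have the matrix inequality
\[
\mathbf A^0\pa_s\Theta+r^{-1}\sum_i\mathbf A^iZ_i\Theta=T\big(\mathbf H\pa_t\Theta+\varphi\mathbf M(\tn\Theta)\big)\ge\frac{\theta_0}{2r}.
\]
Multiply the equation for $W$ by $2w^2W$ and integrate by parts. The terms in which $e^{-2M\Theta}$ is differentiated give the damping $\theta_0M/r$. Equation \eqref{cut} gives $|r\pa_sU|\le C$, so the derivatives of $\mathbf A^0$, $r^{-1}\mathbf A^i$ and $r^{-\eps}$ contribute at most $C/r$. Finally, $2|g\cdot W|\le|g|^2+|W|^2$.
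\end{proof}

\begin{lemma}[Causal past]\label{past}
Let $|U|\le\delta$, with $\delta$ small. A backward causal curve of \eqref{cut} that starts at a point with $y=\bar y$ satisfies
\[
C^{-1}\bar y^{1+1/\nu}\le y\le C\bar y^{1-1/\nu},
\]
and the variation of $\al$ along it tends to zero with $\bar y$.
\end{lemma}

\begin{proof}
Along the curve, \eqref{speed} gives $|\dot\al|\le Cy/r\le Cy^{1-1/\nu}$ and $\dot\tau=-1+O(y/r)$. Since $\la_1<1$, for small $\delta$ and $y_0$ we obtain
\[
\Big|\frac{d\log y}{d\tau}\Big|\le\min\{Cy^{-1/\nu},\ \tau^{-1}+C\}.
\]
The first bound gives $y\asymp\bar y$ as long as $\tau\le C^{-1}\bar y^{1/\nu}$. For larger $\tau$ we integrate the second.
\end{proof}

\section{Nonlinear analysis}\label{sec5}

\begin{proposition}\label{nonlinear}
Let $M$ be large, depending on $k$. Let $m=M+1$, and let $y_0$ be small, depending on $k$ and $M$. Then \eqref{cut} has a smooth solution for $0\le s\le1$. Uniformly in $y'$,
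\begin{equation}\label{Ubound}
|Z^\beta U|\le C_m\,y_0^{\eps/(2\nu)}\,\zeta^Mr^{\eps/2}\qquad\text{for }|\beta|\le k-\lfloor d/2\rfloor-1 .
\end{equation}
\end{proposition}

\begin{proof}
We make the bootstrap assumption
\begin{equation}\label{boot}
\sum_{|\beta|\le k/2+1}|Z^\beta U|\le\delta .
\end{equation}
Multiply the equation by $(\mathbf A^0)^{-1}$, apply $Z^\beta$ with $|\beta|\le k$, and multiply by $\mathbf A^0$. Then $W=Z^\beta U$ solves the equation in Lemma \ref{linear}, with a right side $g_\beta$.

Apart from the derivatives of $\varphi\mathbf f$, each term in $g_\beta$ is a bounded coefficient times a product $Z^{\beta_1}U\cdots Z^{\beta_l}U$. Here $l\ge1$, each $|\beta_i|\le k$, and $\sum|\beta_i|\le k+1$. At most one factor has order larger than $k/2+1$. So \eqref{boot}, \eqref{force} and Lemma \ref{coeff} give
\[
|g_\beta|\le C\sum_{|\beta'|\le k}|Z^{\beta'}U|+C_m\zeta^mr^\eps\mathbf 1_{y\le y_0}.
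\]

Let $E_k=\sum_{|\beta|\le k}\int w^2\mathbf A^0Z^\beta U\cdot Z^\beta U\,d\mathfrak m$. Since $C$ does not depend on $m$ or $M$, we can choose $M$ so large that the damping in Lemma \ref{linear} absorbs the first term. With $m=M+1$ and $E_k(0)=0$, we find
\[
E_k(s)\le C_m\int_0^{y_0}\int_0^{\max T}\zeta^2r^{\eps-1}\,d\tau\,\frac{dy}y\le C_m\int_0^{y_0}y^{\eps/\nu}\,\frac{dy}y\le C_my_0^{\eps/\nu}.
\]
The $Z$-derivatives of $w$ are bounded by $C_mw$. The Sobolev inequality in the variables $(\al,\log y)$ therefore gives \eqref{Ubound}.

Since $k\ge d+4$, this estimate covers all the derivatives in \eqref{boot}. For small $y_0$ it improves \eqref{boot} with $\delta/2$ in place of $\delta$. The continuation criterion completes the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $k=d+4$ and apply Proposition \ref{nonlinear}. By Lemma \ref{past}, on each set $\{y\ge\bar y\}$ the solution of \eqref{cut} is independent of $y'$ once $y'$ is small. Letting $y'\to0$ gives a function $U$ that is smooth for $y>0$ and satisfies \eqref{Ubound}. It solves \eqref{VQS} for $\al$ near $\mathcal K$ and $y\le y_0/4$. Thus \eqref{ansatz} solves \eqref{Euler} there, with the prescribed data. For small $y_1$, Lemma \ref{past} gives part 3.

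To prove smoothness up to $y=0$ for $\tau>0$, repeat the construction with larger $k$ and $M$. The charts $\Psi^m$ differ by smooth changes of variables that fix $y=0$. By part 3, the resulting solutions agree near the boundary. By \eqref{Ubound} and the equation, $U$ has as many continuous derivatives up to $y=0$ as we like once $k$ and $M$ are large.

Part 1 follows from \eqref{form}, \eqref{NJ}, \eqref{Ubound} and
\begin{equation}\label{graderr}
\nabla u-\nabla\tilde u=\tn V+V\otimes\tn\log\tilde c=O(\zeta^Mr^{\eps/2-1}).
\end{equation}

For part 2, let $G=\nabla'F_0+F_1\otimes n_0$. By \eqref{graderr}, $\nabla u=\dot GG^{-1}$ at $y=0$. Let $e(t)$ satisfy $e\cdot n_0=1$ and $Ge=hn$. Then $e\to e_*$, suitably normalized, and
\[
G^{-1}=h^{-1}e\otimes n+G'.
\]
Here $G'n=0$, and $G'$ inverts $\nabla'F_0$ on the tangent spaces, so it is bounded and nondegenerate on them. Therefore $\nabla u=h^{-1}\dot F_1\otimes n+O(h^{-1})$. Lemma \ref{collapse} gives the formula for $\nabla u$.

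By \eqref{F1}, the matrix $G^T\ddot G$ is a multiple of $n_0\otimes n_0$. So $G^T\dot G-\dot G^TG$ is constant in time and equals $\omega_0=\curl u_0$. Hence
\[
\curl u=G^{-T}\omega_0G^{-1}=h^{-1}\big(G'^T\omega_0e\otimes n-n\otimes G'^T\omega_0e\big)+O(1).
\]
The vector $\omega_0e_*$ is orthogonal to $e_*$, and $e_*\cdot n_0=1$. If it is nonzero, it therefore has a nonzero tangential part. This proves part 2.

Finally, let a sequence of data converge in $\mathcal X_a$. The proofs of Lemmas \ref{collapse} and \ref{Fuchs} show that $T$, $F_*$ and $A$ converge in $C^\infty$ and that all bounds in the classes $S^\ell$ and $\cS^\ell$ are uniform. Every later constant is determined by finitely many of these bounds and by positive lower bounds for $T$, $|N|$, $K$, $A$ and $h\tau^{-\si}$. This gives the local uniformity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\underline{Step 1: Embedding.} Suppose that every boundary point is a regular collapse point, and that $F_0(t,\cdot)$ is an embedding for $t\le T_*:=\min T$. Apply Theorem \ref{thm2} with $\mathcal K=\pa\Omega$. Since
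\[
\nabla'(\Psi-F_0)=O(yr^{\si-1})=O(y^{1-(1-\si)/\nu}),
\]
the surfaces $\Psi(t,\pa\Omega,y)$ are normal graphs over $\Gamma_t$ for small $y$. They are strictly ordered because $J>0$. So $\Psi(t,\cdot)$ is injective for $t\le T_*$. The distance $z$ from $\Psi$ to $\Gamma_t$ equals $n\cdot(\Psi-F_0)+O(y^2)$, and hence
\begin{equation}\label{dist}
z=X_\al\,(1+O(r^\eps)),\qquad z\asymp yr^\si .
\end{equation}
In particular, the solution is defined in a collar of $\Gamma_t$ of fixed width for all $t\le T_*$.

\medskip
\noindent\underline{Step 2: Data near the boundary.} Let $\Omega$ be the unit ball and $\varrho=\varpi^{1/\ga}$. Near $\pa\Omega$ take
\[
u_0=y\,v(\al)+\ell y^2n_0,
\]
with $v$ tangential and $\ell$ constant. By Remark \ref{rest}, every point is a collapse point, and $T$ is a constant multiple of $K^{-1/2}$. Choose $\varpi$ so that $T$ has a unique, nondegenerate minimum at a point $\al_*$. Choose $v(\al_*)\ne0$, so that $(\curl u_0)e_*\ne0$ there.

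The parameter $\ell$ does not affect $F_0$, $F_1$ or $R_2$. It changes $F_2$ by $\ell gn_0$, where
\[
\ddot g=\tfrac{2\ga(b+1)}bKh^{-\ga-1}g,\qquad g(0)=0,\quad\dot g(0)=1 .
\]
The function $g$ is positive and increasing. By Lemma \ref{Fuchs}(3), $\lim\tau^{\nu-\si}g>0$. Hence $A>0$ on all of $\pa\Omega$ for large $\ell$. Step 1 now gives a solution in an annulus $1-3\delta_1\le|x|\le1$ for $t\le T_*$, which is singular only at $(T_*,\al_*)$.

\medskip
\noindent\underline{Step 3: A solution in the whole ball.} Let $\psi$ be a smooth cutoff equal to $1$ for $|x|\ge1-2\delta_1$ and to $0$ for $|x|\le1-3\delta_1$. For $t_0<T_*$, take $(\psi u,\rho^\psi,p^\psi)(t_0)$ as new data. They belong to $\mathcal X_a$, and they are isentropic if $a=\frac2{\ga-1}$.

On $|x|\le1-\delta_1/2$, they are bounded in every $C^j$ and bounded away from vacuum, uniformly in $t_0$. So they launch a smooth solution on $|x|\le1-\delta_1$ for a time independent of $t_0$. If $t_0$ is close to $T_*$, this solution exists up to $T_*$, and it agrees with the annular one for $1-\frac32\delta_1\le|x|\le1-\delta_1$ by finite speed of propagation. Gluing the two gives a reference solution in the whole ball.

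The new data again have only regular collapse points. Indeed, the Taylor coefficients of the flow map of a smooth solution solve the hierarchy of Section \ref{sec2}. The old labels are smooth functions of the new ones, with $y$ multiplied by $1/h(t_0)$ to leading order. So the new waiting time is $T-t_0$. The new second coefficient is $h(t_0)^{-2}F_2$ plus terms involving $F_0$, $F_1$ and their tangential derivatives. These terms are $O(\tau^{\si-1})=o(\tau^{\si-\nu})$, so $A$ is replaced by $h(t_0)^{-2}A>0$. The vorticity condition still holds, by part 2 of Theorem \ref{thm2}. We now rename $t_0$ as the initial time.

\medskip
\noindent\underline{Step 4: Openness.} For nearby data, the following conditions persist: all boundary points are regular collapse points; $T$ has a unique nondegenerate minimum, at a point that we again call $\al_*$; the vorticity condition holds there; and the surfaces $\Gamma_t$ are embedded and uniformly convex.

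Step 1 gives a solution in a collar $z\le\delta_2$ of uniform width. By Lemma \ref{past}, the causal past of the zone $\delta_2/2\le z\le\delta_2$ stays in a region $z\ge\delta_3>0$, again uniformly.

For the reference solution, the causal past of $\{z\ge\delta_3/2,\ t\le T_*\}$ is compact in the gas, by the same lemma. This solution is smooth there and extends slightly beyond $T_*$. Hence sufficiently close data launch a smooth solution on $\{z\ge\delta_3\}$ up to their own time $T_*$. By uniqueness it agrees with the collar solution in the zone above. This defines $\mathcal U$ and proves parts 1 and 2, with $x_*=F_0(T_*,\al_*)$.

\medskip
\noindent\underline{Step 5: Parts 3 and 4.} If $\Psi(T_*,\al,y)=x_*+zn_*$, then $\al-\al_*=O(y)$ and $\tau=O(y^2)$. By \eqref{asym}, \eqref{dist} and Lemma \ref{profile}, the quantities $z$, $-(u-u_0(\al_*))\cdot n_*$, $c$ and $\rho$ are asymptotic to positive multiples of
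\[
y^{(\nu+\si)/\nu},\qquad y^{(\nu+\si-1)/\nu},\qquad y^{(\nu+\si-1)/\nu},\qquad y^{(a\nu-\si)/\nu},
\]
respectively. The tangential part of $u-u_0(\al_*)$ is of lower order. This gives part 3.

Part 4 follows from $\rho\asymp y^ar^{-\si}\le r^{a\nu-\si}$, $p\lesssim r^{b\nu-\ga\si}$ and $r\ge T_*-t$. The lower bound for $\sup\rho$ is attained at $\al=\al_*$ and $y=(T_*-t)^\nu$.

\medskip
\noindent\underline{Step 6: Part 5.} Let $a=\frac2{\ga-1}$. Then $\nu+\si=2$ and $a\nu-\si=a$. Part 3 gives $c^2\sim C_2^2z$, which is \eqref{PV}. For the second assertion we use a convexity argument of the kind found in \cite{Serre,Sid85}.

Pass to the frame of the particle $\al_*$, with origin at $x_*$ and with $x_1$ along $n_*$. Near the origin, $\Gamma_{T_*}$ is the graph $x_1=\mathsf q(x')+O(|x'|^3)$, where $\mathsf q$ is a positive definite quadratic form. On the cap $\Omega(T_*)\cap\{x_1<\ell^2\}$ we have
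\[
|x'|\lesssim\ell,\qquad y\lesssim\ell^\nu,\qquad\tau\lesssim\ell^2,\qquad\rho\lesssim\ell^a,\qquad|u|\lesssim\ell .
\]
Write $x=(\ell^2\hat x_1,\ell\hat x')$ and $\hat z=\hat x_1-\mathsf q(\hat x')$. As $\ell\to0$, \eqref{asym} and \eqref{dist} give, for $\hat z>0$,
\[
\ell^{-a}\rho\to C_3\hat z^{a/2},\qquad\ell^{-1}u_1\to-C_1\hat z^{1/2}+\mathsf l\cdot\hat x'
\]
for a constant vector $\mathsf l$. The term $\mathsf l\cdot\hat x'$ is odd and integrates to zero. By dominated convergence there is $\theta_1>0$, locally uniform in the data, such that for small $\ell$,
\begin{equation}\label{mean}
-\int_{x_1<\ell^2}\rho u_1\,dx\ge\theta_1\ell\int_{x_1<\ell^2}\rho\,dx\qquad\text{at }t=T_* .
\end{equation}

For a weak continuation, set
\[
I(s)=\int\rho(T_*+s,x)\,(\ell^2-\theta_1\ell s-x_1)_+\,dx .
\]
If the positive part is replaced by a smooth convex approximation $\phi$, the conservation laws give
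\[
I''=\int\phi''\,\big(\rho(u_1+\theta_1\ell)^2+p\big)\,dx\ge0 .
\]
The integrability assumptions justify the cutoff at infinity. Passing to the limit and using \eqref{mean}, we get $I(s)\ge I(0)>0$. Take $\ell=\theta_1s/2$. Then there is positive mass in $x_1<-\theta_1^2s^2/4$ at time $T_*+s$.

On the other hand, by uniform convexity, $\Gamma_{T_*+s}$ lies in $x_1\ge-C\|u_0\|_{C^1(\pa\Omega)}^2s^2$. The reference data vanish on the boundary. After shrinking $\mathcal U$, part 5 therefore holds with $C_4=\theta_1^2/8$.
\end{proof}

\appendix
\section{A Fuchsian lemma}

\begin{lemma}\label{Fuchs}
Let $q+\eps<0$, $P\in S^\eps$ and $g\in S^\ell$. Let $G$ be a solution, smooth for $0<\tau\le T(\al)$, of
\[
\tau^2\pa_\tau^2G=\big(q(q-1)\,n_*\otimes n_*+P\big)G+g .
\]
\begin{enumerate}
\item If $\ell<q$, then $G\in S^\ell$.
\item If $\ell=q+\eps$, then $G-A\tau^qn_*\in S^{q+\eps}$ for a smooth function $A(\al)$.
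\item For the scalar equation $\tau^2\pa_\tau^2G=(q(q-1)+P)G$, either $\tau^{-q}G$ has a nonzero limit or $G\to0$ as $\tau\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use a local orthonormal frame whose first vector is $n_*(\al)$. Then $W=(G,\tau\pa_\tau G)$ solves
\[
\tau\pa_\tau W=(W_0+\tilde P)W+\tilde g,\qquad\tilde P\in S^\eps,\quad\tilde g\in S^\ell .
\]
The matrix $W_0$ is constant and diagonalizable. Its eigenvalues are $q$, which is simple, and $0$, $1$, $1-q$. Since $\tilde P$ is integrable with respect to $d\tau/\tau$, Gronwall's inequality gives $|W|\lesssim\tau^{\min\{q,\ell\}}$ in the first two cases. By induction, each $\al$-derivative of $W$ solves the same system with forcing $O(\tau^\ell)$, so it obeys the same bound. The equation controls the $\tau$-derivatives. This proves the first part.

In the second case, we now have $\tilde PW+\tilde g\in S^{q+\eps}$. Integrate each eigencomponent. The component with eigenvalue $q$ is a smooth multiple of $\tau^q$ modulo $S^{q+\eps}$. The others lie in $S^{q+\eps}$, because their eigenvalues exceed $q+\eps$.

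In the scalar case the eigenvalues are $q$ and $1-q>1$. If the coefficient of $\tau^q$ vanishes, the same integration improves $W=O(\tau^{q+j\eps})$ to $W=O(\tau^{q+(j+1)\eps})$, and we repeat this until the exponent is positive.
\end{proof}

\end{document}
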